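\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\Cyc}{\operatorname{Cyc}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\map}{\operatorname{map}}
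\newcommand{\Ob}{\operatorname{Ob}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\sm}[1]{\langle #1\rangle}

\title{Cyclotomic homotopy type of unital associative algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction.}

The Hochschild homology $HH_\bullet(A)$ of an associative unital algebra $A$ over a field $k$ is more than a graded vector space. It always carries the Connes--Tsygan differential. When $k$ is perfect of odd characteristic, Kaledin \cite{K1} showed that it also carries a Cartier map, whatever the algebra, and his Hochschild--Witt complex \cite{K4} adds further structure of this kind.

Topology provides such a structure over any commutative ring $k$. The topological Hochschild homology $THH(A)$ is a cyclotomic spectrum and a module over $THH(k)$, and it determines $HH_\bullet(A)$. Its Frobenius map takes the place of the Cartier map in Mathew's proof \cite{Ma} of the non-commutative Hodge-to-de Rham degeneration theorem \cite{K3}. It is also the main tool in recent work such as \cite{BGW} and \cite{Mat}.

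These results leave two questions open. Is there yet more structure on Hochschild homology? And do the known structures obey constraints beyond their axioms?

We show that for arbitrary algebras, the answer to both questions is no. Call a map of $k$-algebras a {\em Hochschild equivalence} if it induces an isomorphism on Hochschild homology, taken in the derived sense when the algebras are not flat. Let $W$ be the class of such maps in the category $\Alg(k)$ of ordinary associative unital $k$-algebras.

\begin{main}
For any commutative ring $k$, the functor $THH$ identifies the $\infty$-categorical localization $\Alg(k)[W^{-1}]$ with the $\infty$-category of connective cyclotomic $THH(k)$-modules $M$ equipped with a map $THH(k)\to M$.
\end{main}

Thus every such $M$ comes from an ordinary algebra. Two algebras are joined by a chain of Hochschild equivalences exactly when they give the same $M$. Every invariant of algebras that inverts Hochschild equivalences factors uniquely through the cyclotomic structure, and so does every natural operation between such invariants.

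Read in the other direction, the theorem defines cyclotomic modules in terms of rings and the classical Hochschild complex alone. For example, in the localized category we have
$$
\Map(k[x],A)\cong\Omega^\infty TR(A),\qquad
\Map(k\times k,A)\cong\Omega^\infty TC(A).
$$
So up to Hochschild equivalence, an element of an algebra is a Witt vector, and an idempotent is a class in topological cyclic homology.

\medskip

The statement is modelled on the theorems of Kan--Thurston \cite{KT} and Thomason \cite{Th}, which represent spaces by groups and connective spectra by symmetric monoidal categories. The closest earlier results in our subject are the following.
\begin{itemize}
\item Ramzi, Sosnilo and Winges \cite{RSW} present localizing motives as a localization of stable $\infty$-categories.
\item Antieau and Nikolaus \cite{AN} recover a bounded below $p$-typical cyclotomic spectrum from its $TR$, and McCandless \cite{Mc} shows that $TR$ is corepresented by the reduced $THH$ of the affine line.
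\item Efimov \cite{Ef} corepresents $TR$ and $TC$ of connective rings in localizing motives.
\end{itemize}
Our proof uses neither motives nor $K$-theory. One half of it is a linearization argument in the manner of Dundas--McCarthy \cite{DM} and Lindenstrauss--McCarthy \cite{LM}, applied to a form of $TR$ with coefficients (compare \cite{KMN} and the trace theories of \cite{K2}). The other half uses the cone ring of Karoubi and Wagoner \cite{Kar,Wa}.

The algebras that we construct are very large. The theorem does not say which cyclotomic modules come from smooth and proper DG algebras, and we do not solve that problem.

\medskip

Section~\ref{pre.sec} lists the standard facts that we use. In Section~\ref{quiv.sec}, we compute maps from the $THH$ of a cyclic quiver to an arbitrary cyclotomic module. In Section~\ref{dens.sec}, we deduce that every connective cyclotomic module is canonically a colimit of the $THH$ of path categories. Section~\ref{cone.sec} realizes such colimits by ordinary $k$-linear categories. In Section~\ref{comp.sec}, we prove the theorem, first for categories (Theorem~\ref{cat.thm}) and then for algebras (Theorem~\ref{alg.thm}).

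\section{Preliminaries.}\label{pre.sec}

We work with $\infty$-categories, and we form localizations of large categories in a larger universe. A spectrum is {\em $m$-connective} if its homotopy groups vanish in degrees $<m$, and {\em connective} if this holds for $m=0$. Abelian groups are treated as Eilenberg--Mac Lane spectra. An unadorned $\otimes$ is the smash product over the sphere spectrum $\Ss$, and $|-|$ is geometric realization. We write $\T$ for the circle group and $C_w\subset\T$ for its subgroup of order $w$.

We need three facts about spectra.
\begin{enumerate}
\item[(S1)] $\Omega^\infty$ commutes with the realization of simplicial connective spectra.
\item[(S2)] If $E$ is $m$-connective and $m\geq1$, the fiber of $\Sigma^\infty\Omega^\infty E\to E$ is $2m$-connective.
\item[(S3)] Realization commutes with limits of towers of simplicial connective spectra. Indeed, in any bounded range of degrees it is computed by a fixed finite skeleton.
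\end{enumerate}

Fix a commutative ring $k$. Let $\Cat(k)$ be the ordinary category of small $k$-linear categories and $k$-linear functors. Let $\Cat_*(k)$ be the category of those with a marked object. Then $\Alg(k)\subset\Cat_*(k)$ is the full subcategory of categories with one object.

We abbreviate $THH(\A)$ to $T(\A)$. As a spectrum, $T(\A)=|B_\bullet(\A)|$, where
$$
B_n(\A)=\bigoplus_{a_0,\dots,a_n\in\Ob\A}\A(a_0,a_1)\otimes\dots\otimes\A(a_n,a_0).
$$
We use cyclotomic spectra in the sense of \cite{NS}. A {\em cyclotomic module} is a module over $T(k)$ in cyclotomic spectra. Explicitly, it is a $\T$-equivariant $T(k)$-module $M$ with equivariant module maps $\phi_p:M\to M^{tC_p}$, one for each prime $p$. Here $T(k)$ acts on the target through its own Frobenius map, and $\T$ acts through $\T\cong\T/C_p$.

Let $\Cyc(k)$ be the $\infty$-category of connective cyclotomic modules, and let $\Cyc_*(k)$ be that of objects of $\Cyc(k)$ equipped with a map from $T(k)$. We have functors
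$$
T:\Cat(k)\to\Cyc(k),\qquad T:\Cat_*(k)\to\Cyc_*(k).
$$
The following facts are standard.
\begin{enumerate}
\item[(T1)] The forgetful functor from $\Cyc(k)$ to spectra is conservative and preserves colimits. Write $\map_\T$ for the spectrum of equivariant $T(k)$-linear maps. Then the spectrum $\map(N,M)$ of cyclotomic maps is the fiber of
$$
\map_\T(N,M)\to\prod_p\map_\T(N,M^{tC_p}),\qquad f\mapsto f^{tC_p}\circ\phi_p-\phi_p\circ f.
$$
See \cite[Sections II.1 and IV.2]{NS}.
\item[(T2)] $T$ preserves disjoint unions and filtered colimits. It depends only on the category $\Perf(\A)$ of perfect modules, and it sends exact sequences of such categories to cofiber sequences \cite{BM}.
\item[(T3)] Suppose that $\A$ is the $k$-linearization of an ordinary category with cyclic nerve $Y$. Then $T(\A)\cong T(k)\otimes\Sigma^\infty_+Y$, and the Frobenius of the second factor is induced by the edgewise subdivision isomorphism $Y\cong Y^{C_p}$ (see \cite[Section IV.3]{NS}).
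\item[(T4)] A grading on the morphisms of $\A$ induces a grading on $T(\A)$, naturally in graded functors, and $\phi_p$ multiplies degrees by $p$ (see \cite[Appendix A]{AMMN}).
\item[(T5)] $T(\A)\otimes_{T(k)}k$ is the derived Hochschild complex of $\A$ over $k$. Since $\pi_0T(k)=k$, a bounded below $T(k)$-module $M$ is $m$-connective if and only if $M\otimes_{T(k)}k$ is.
\end{enumerate}

\begin{defn}
A functor $\A\to\B$ in $\Cat(k)$ is a {\em Hochschild equivalence} if it induces a quasiisomorphism of derived Hochschild complexes over $k$. The class of such functors is denoted by $W$.
\end{defn}

By (T1) and (T5), $W$ is exactly the class of functors inverted by $T$.

\begin{lemma}\label{tate.le}
Let $M$ be a connective spectrum with a $\T$-action, let $Z$ be a finite $C_w$-set, and put $Y=\T\times_{C_w}Z$. Let $D=M^Y$ be the spectrum of maps from $Y$ to $M$. Then the natural sequence
$$
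D_{h\T}[1]\to D^{h\T}\to\prod_p(D^{tC_p})^{h\T}
$$
is a fiber sequence. Moreover, for every $p$, restriction to fixed points gives an equivalence $D^{tC_p}\cong(M^{tC_p})^{Y^{C_p}}$.
\end{lemma}

\begin{proof}
The cofiber of the first map is $D^{t\T}$. By \cite[Lemma II.4.2]{NS}, the third term is its profinite completion. But $D^{t\T}\cong(M^Z)^{tC_w}$ is already complete. Indeed, it is the limit of the spectra $(\tau_{\leq i}M^Z)^{tC_w}$ by \cite[Lemma I.2.6]{NS}, and each of these is annihilated by a power of $w$. For the second claim, note that $Y$ is obtained from $Y^{C_p}$ by attaching finitely many free $C_p$-cells.
\end{proof}

\section{Cyclic quivers.}\label{quiv.sec}

Fix an integer $n\geq0$, and read indices modulo $n+1$. For an abelian group $V$ and a finite pointed set $S$, write $V[S]=\Omega^\infty(V\otimes\Sigma^\infty S)$. This is the sum of copies of $V$ numbered by $S\setminus\{*\}$.

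Let $I=(I_0,\dots,I_n)$ be a collection of finite pointed sets, and put $\sm{I}=I_0\wedge\dots\wedge I_n$. Consider the quiver with vertices $0,\dots,n$ whose arrows from $j$ to $j+1$ are numbered by $I_j\setminus\{*\}$. Let $C(I)$ be its $k$-linear path category. Then
\begin{equation}\label{hom.eq}
\Hom(C(I),\A)=\coprod_{a_0,\dots,a_n}\ \prod_j\A(a_j,a_{j+1})[I_j].
\end{equation}
In particular, $C(I)$ is contravariant in $I$. The functor induced by a map $I\to I'$ fixes the objects and sends each arrow to the sum of its preimages.

For $J\subset\{0,\dots,n\}$, let $I^J$ be obtained from $I$ by replacing $I_j$ with the point for all $j\notin J$. Let $R_I(\A)$ be the total cofiber of the cube $J\mapsto\Sigma^\infty_+\Hom(C(I^J),\A)$. By \eqref{hom.eq},
$$
R_I(\A)=\bigoplus_{a_0,\dots,a_n}\ \bigotimes_j\Sigma^\infty\bigl(\A(a_j,a_{j+1})[I_j]\bigr).
$$
The counit of $\Sigma^\infty\Omega^\infty$ therefore gives a map
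\begin{equation}\label{r.eq}
R_I(\A)\to B_n(\A)\otimes\sm{I},
\end{equation}
natural in $I$ and in $\A$.

For $m\geq1$, we can take every $I_j$ to be a finite simplicial model of the sphere $S^m$. A functor of $I$ with values in spectra then yields a simplicial spectrum. We denote its realization by writing $S^m$ in place of $I$. Throughout, we put
$$
d=m(n+1).
$$

\begin{lemma}\label{r.le}
For any $\A$, the fiber of the map $R_{S^m}(\A)\to B_n(\A)[d]$ induced by \eqref{r.eq} is $(d+m)$-connective.
\end{lemma}

\begin{proof}
By (S1), each summand of this map is a product of $n+1$ maps of the form $\Sigma^\infty\Omega^\infty(\Sigma^mV)\to\Sigma^mV$. Their sources and targets are $m$-connective, and their fibers are $2m$-connective by (S2).
\end{proof}

Now grade $C(I)$ by the length of paths. The length of a cycle is a multiple of $n+1$, so by (T4) we have a decomposition
$$
T(C(I))=T(k)^{\oplus(n+1)}\oplus N(I),\qquad N(I)=\bigoplus_{w\geq1}N_w(I),
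$$
natural in $I$. Here $N_w(I)$ is the part of degree $w(n+1)$, and $\phi_p$ maps $N_w(I)$ to $N_{pw}(I)^{tC_p}$.

Let $X=\sm{I}\setminus\{*\}$. This is the set of cycles that go around the quiver once. The cyclic nerve of a free category has one circle for each non-empty cyclic word, so (T3) gives
\begin{equation}\label{y.eq}
N_w(I)\cong T(k)\otimes\Sigma^\infty_+Y_w,\qquad Y_w=\T\times_{C_w}X^w.
\end{equation}
The Frobenius comes from the identification $Y_w\cong Y_{pw}^{C_p}$. The description \eqref{y.eq} is not natural in $I$. We use it only to check properties of natural maps for one $I$ at a time.

The identity functor of $C(I)$ is a point of \eqref{hom.eq}, and its components are linear combinations of arrows. By \eqref{r.eq} and the map $B_n\to|B_\bullet|$, it gives a map
$$
u_I:\Ss\to N_1(I)\otimes\sm{I}.
$$
In terms of \eqref{y.eq}, we have $u_I=\sum_{x\in X}[x]\otimes x$, where $[x]$ is a point of the circle $\T\times\{x\}$. The maps $u_I$ are coherently compatible with changes of $I$, since this holds strictly for the identity functors.

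For $M\in\Cyc(k)$, put
$$
E(I)=\map(N(I),M).
$$
Evaluation on $u_I$ is then a natural map $\ev:E(I)\to M\otimes\sm{I}$.

\begin{prop}\label{e.prop}
The spectrum $E(I)$ is connective, and it vanishes if one of the sets $I_j$ is a point. The fiber of $\ev:E(S^m)\to M[d]$ is $(2d-1)$-connective.
\end{prop}

\begin{proof}
The vanishing is clear from \eqref{y.eq}.

Let $D_w(I)$ be the spectrum of $T(k)$-linear maps from $N_w(I)$ to $M$, with its $\T$-action. By (T1), $E(I)$ is the fiber of a map
$$
\prod_{w\geq1}D_w(I)^{h\T}\to\prod_{w\geq1}\ \prod_{p\mid w}\map_\T(N_{w/p}(I),M^{tC_p}).
$$
The term $f^{tC_p}\circ\phi_p$ preserves the index $w$, and the term $\phi_p\circ f$ increases it. Restricting both products to $w\geq r$ therefore defines a natural complete decreasing filtration $F^rE(I)$. Its quotient $\gr^wE(I)$ is the fiber of the composition
$$
D_w(I)^{h\T}\to\prod_p(D_w(I)^{tC_p})^{h\T}\to\prod_{p\mid w}\map_\T(N_{w/p}(I),M^{tC_p}).
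$$
Here the second map comes from the pairing $D_w^{tC_p}\otimes N_w^{tC_p}\to M^{tC_p}$ and the Frobenius of $N(I)$.

By \eqref{y.eq}, we have $D_w(I)\cong M^{Y_w}$, and the second map is restriction to $Y_w^{C_p}$. This space is $Y_{w/p}$ if $p\mid w$ and is empty otherwise. By Lemma~\ref{tate.le}, the second map is an equivalence, and we obtain a natural identification
\begin{equation}\label{gr.eq}
\gr^wE(I)\cong D_w(I)_{h\T}[1].
\end{equation}
Since $Y_w$ has dimension $1$, this spectrum is connective. The tower $E(I)/F^rE(I)$ thus consists of connective spectra and is surjective on $\pi_0$. Its limit $E(I)$ is therefore connective.

The map $\ev$ factors through $\gr^1E(I)=D_1(I)^{h\T}\cong M^X$. By the formula for $u_I$, the induced map $\gr^1E(I)\to M\otimes\sm{I}$ is an equivalence. So the fiber of $\ev$ is $F^2E(I)$.

It remains to estimate $F^2E(S^m)$. Let $N_w(I)^\vee$ be the dual of the finite $T(k)$-module $N_w(I)$. It is $(-1)$-connective, and
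$$
D_w(I)=N_w(I)^\vee\otimes_{T(k)}M.
$$
The Hochschild homology of a path category is computed by the standard bimodule resolution of length one. In degree $w(n+1)$, both terms of the resulting complex are spanned by closed paths of this length with a chosen starting vertex. Hence $N_w(I)^\vee\otimes_{T(k)}k$ is naturally a complex in homological degrees $0$ and $-1$, and each of its two terms is a sum of $n+1$ copies of $k[\sm{I}^{\wedge w}]$.

When every $I_j$ is $S^m$, the simplicial set $\sm{I}^{\wedge w}$ is a sphere of dimension $wd$. By (T5), the realization of $N_w(I)^\vee$ is then $(wd-1)$-connective, and so is $D_w(S^m)$. By \eqref{gr.eq}, $\gr^wE(S^m)$ is $wd$-connective. Finally, by (S3), $F^2E(S^m)$ is the limit of a tower of $2d$-connective spectra. It is therefore $(2d-1)$-connective.
\end{proof}

\section{Density.}\label{dens.sec}

Let $\F\subset\Cat(k)$ be a small full subcategory that contains, up to isomorphism, exactly the path categories of finite quivers. Let $\Pp(\F)$ be the $\infty$-category of presheaves of spaces on $\F$. For a functor $K$ from $\F$ to spectra or to $\Cyc(k)$, denote by
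$$
K_!(\Phi)=\operatorname*{colim}_{F\in\F,\ \xi\in\Phi(F)}K(F)
$$
its left Kan extension to $\Pp(\F)$. For a fixed $\Phi$, the operation $K\mapsto K_!(\Phi)$ preserves colimits and connectivity bounds. If $K=\Sigma^\infty_+\Hom(C,-)$ with $C\in\F$, then
\begin{equation}\label{yon.eq}
K_!(\Phi)\cong\Sigma^\infty_+\Phi(C).
\end{equation}

Any $\A\in\Cat(k)$ and any $M\in\Cyc(k)$ define presheaves
$$
h_\A(F)=\Hom(F,\A),\qquad\Phi_M(F)=\Map(T(F),M).
$$

\begin{prop}\label{dens.prop}
The natural maps
$$
T_!(h_\A)\to T(\A),\qquad T_!(\Phi_M)\to M
$$
are equivalences.
\end{prop}

\begin{proof}
By (T1), it suffices to look at the underlying spectra, where $T_!(\Phi)=|B_{\bullet!}(\Phi)|$.

By \eqref{yon.eq}, the map $R_{I!}(h_\A)\to R_I(\A)$ is an equivalence for every $I$. Apply Lemma~\ref{r.le} and let $m$ tend to infinity. We see that $B_{n!}(h_\A)\to B_n(\A)$ is an equivalence for every $n$. This proves the first claim.

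For the second claim, let $O=\Phi_M(k)$. The summands of $B_n(F)$ are numbered by $(\Ob F)^{n+1}$, compatibly with faces and degeneracies. We thus have a natural simplicial map
$$
B_\bullet(F)\to\Sigma^\infty_+(\Ob F)^{\bullet+1}\otimes T(F).
$$
A point $\xi\in\Phi_M(F)$ gives maps $T(F)\to M$ and $\Ob F=\Hom(k,F)\to O$. Passing to the colimit, we obtain a simplicial map
$$
\theta_\bullet:B_{\bullet!}(\Phi_M)\to\Sigma^\infty_+O^{\bullet+1}\otimes M.
$$
The space $O$ contains the zero map, so $|O^{\bullet+1}|$ is contractible. Hence $|\theta_\bullet|$ is our map $T_!(\Phi_M)\to M$, and it suffices to show that each $\theta_n$ is an equivalence.

We have $\Phi_M(C(I))\cong O^{n+1}\times\Omega^\infty E(I)$, naturally in $I$. Moreover, $E(I^J)=0$ for every proper subset $J$. By \eqref{yon.eq},
$$
R_{I!}(\Phi_M)\cong\Sigma^\infty_+O^{n+1}\otimes\Sigma^\infty\Omega^\infty E(I).
$$
Consider the composition of \eqref{r.eq} with $\theta_n$. By the Yoneda lemma, it sends $\xi\in\Phi_M(C(I))$ to the pair formed by its restrictions to the $n+1$ objects and its value on $u_I$. In other words, it is the product of the identity of $\Sigma^\infty_+O^{n+1}$ with the map
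$$
\Sigma^\infty\Omega^\infty E(I)\longrightarrow E(I)\xrightarrow{\ \ev\ }M\otimes\sm{I}.
$$
Now take every $I_j$ to be $S^m$. By (S1) and Proposition~\ref{e.prop}, the realization of this map is
$$
\Sigma^\infty\Omega^\infty E(S^m)\to E(S^m)\to M[d].
$$
The fiber of the second arrow is $(2d-1)$-connective. So $E(S^m)$ is $d$-connective, and the fiber of the first arrow is $2d$-connective by (S2). Therefore the composition
$$
R_{S^m!}(\Phi_M)\to B_{n!}(\Phi_M)[d]\xrightarrow{\ \theta_n\ }\Sigma^\infty_+O^{n+1}\otimes M[d]
$$
has $(2d-1)$-connective fiber. By Lemma~\ref{r.le}, its first arrow has $(d+m)$-connective fiber. Since $d\geq m$, the fiber of $\theta_n$, before the shift by $d$, is $(m-1)$-connective. This holds for every $m$, so that fiber is zero.
\end{proof}

\section{Cones.}\label{cone.sec}

The functor $T$ does not preserve pushouts. In this section we construct substitutes for colimits in $\Cat(k)$ that $T$ does send to colimits. We begin with a standard form of excision.

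\begin{lemma}\label{exc.le}
Let $\A\subset\B$ be a full subcategory. Let $q:\B\to\Qq$ be a full functor that sends $\A$ to zero objects and whose image contains every non-zero object of $\Qq$. Assume that for each $x\in\B$, the kernel of
$$
\B(-,x)\to\Qq(q(-),q(x))
$$
is a direct sum of modules represented by objects of $\A$. Then $T(\A)\to T(\B)\to T(\Qq)$ is a cofiber sequence.
\end{lemma}

\begin{proof}
In the derived category of $\B$-modules, the kernel lies in the localizing subcategory generated by $\A$. The quotient $\Qq(q(-),q(x))$ vanishes on $\A$, so it is right-orthogonal to this subcategory. Hence the spectrum of maps from $y$ to $x$ in the Verdier quotient is $\Qq(q(y),q(x))$. Thus $\Perf(\A)\to\Perf(\B)\to\Perf(\Qq)$ is exact, and (T2) applies.
\end{proof}

Let $\Gamma$ be the ring of integer $\N\times\N$-matrices with finitely many non-zero entries in each row and each column. Let $\overline\Gamma$ be its quotient by the ideal of finite matrices. This quotient is torsion-free, so the sequence defining it stays exact after tensoring with any abelian group.

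For $\A\in\Cat(k)$, define a category $\Gamma\A$ as follows. It has objects $a$ and $a^\infty$ for each $a\in\A$, and one new zero object $0$. Its morphisms are
\begin{gather*}
\Gamma\A(a,b)=\A(a,b),\qquad\Gamma\A(a^\infty,b^\infty)=\Gamma\otimes_\Z\A(a,b),\\
\Gamma\A(a,b^\infty)=\Gamma\A(a^\infty,b)=\A(a,b)^{\oplus\N},
\end{gather*}
and composition is matrix multiplication. Let $\overline\Gamma\A$ be the category $\overline\Gamma\otimes_\Z\A$ with a new zero object $0$. There is a projection $\Gamma\A\to\overline\Gamma\A$ that sends $a^\infty$ to $a$ and $a$ to $0$.

Lemma~\ref{exc.le} applies to $\A\to\Gamma\A\to\overline\Gamma\A$. Moreover, $\Gamma\A$ is Morita-equivalent to $\Gamma\otimes_\Z\A$. Repeating a matrix infinitely often along the diagonal gives an endofunctor $\Psi$ of $\Perf(\Gamma\otimes_\Z\A)$ with $\Psi\cong\id\oplus\Psi$ (see \cite{Wa}). By additivity, the identity acts by zero on the homotopy groups of $T(\Gamma\A)$. We conclude that
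\begin{equation}\label{sus.eq}
T(\Gamma\A)=0,\qquad T(\overline\Gamma\A)\cong T(\A)[1],
\end{equation}
naturally in $\A$.

Let $V$ be the category $0\leftarrow\frac12\to1$.

\begin{lemma}\label{p.le}
There is a functor $P$ from $V$-diagrams $\A\leftarrow\R\to\B$ in $\Cat(k)$ to $\Cat(k)$, with a natural functor $\A\to P$ and a natural equivalence
$$
T(P)\cong T(\A)\sqcup_{T(\R)}T(\B)
$$
of objects under $T(\A)$.
\end{lemma}

\begin{proof}
Denote the two functors by $f:\R\to\A$ and $g:\R\to\B$. Let $P$ be the full subcategory of the strict fiber product
$$
\Gamma\A\times_{\overline\Gamma\A}\overline\Gamma\R\times_{\overline\Gamma\B}\Gamma\B
$$
spanned by the objects $(a,0,0)$, $(0,0,b)$ and $(f(r)^\infty,r,g(r)^\infty)$. The objects of the first two kinds span $\A\sqcup\B$.

The projection $P\to\overline\Gamma\R$ is full. On maps into an object of the third kind, its kernel is the sum of countably many copies of the modules represented by $(f(r),0,0)$ and $(0,0,g(r))$. By Lemma~\ref{exc.le}, we have a cofiber sequence
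$$
T(\A)\oplus T(\B)\to T(P)\to T(\overline\Gamma\R).
$$
The projections to $\Gamma\A$ and $\Gamma\B$ map it to the cofiber sequence
$$
T(\A)\oplus T(\B)\to T(\Gamma\A)\oplus T(\Gamma\B)\to T(\overline\Gamma\A)\oplus T(\overline\Gamma\B),
$$
and the map is the identity on the first term. By \eqref{sus.eq}, $T(P)$ is therefore naturally the cofiber of $(T(f),T(g)):T(\R)\to T(\A)\oplus T(\B)$. Changing the sign on $T(\B)$ identifies this cofiber with the pushout.
\end{proof}

Let $V^\infty$ be the union of the categories $V^n$, where $V^n\subset V^{n+1}$ is given by appending $0$. Its objects are the faces of an infinite cube, and its morphisms go from a face to its subfaces.

\begin{lemma}\label{cof.le}
There is a cofinal functor $V^\infty\to\Delta^o$ that sends $(0,0,\dots)$ to the one-element set.
\end{lemma}

\begin{proof}
Label a vertex $v=(v_1,v_2,\dots)$ of the cube by the largest $i$ with $v_i=1$, and by $0$ if there is no such $i$. Send a face to the set of labels of its vertices. This gives a functor $V^\infty\to Q^o$, where $Q$ is the poset of non-empty finite subsets of $\{0,1,\dots\}$.

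To see that this functor is cofinal, take $S\in Q$. We must show that the union $K_S$ of the faces whose labels all lie in $S$ is contractible. If $S=\{0\}$, then $K_S$ is a point. Otherwise let $s=\max S$. Then
$$
K_S=\bigl([0,1]^{s-1}\times\{1\}\bigr)\cup\bigl(K_{S\setminus\{s\}}\times[0,1]\bigr)\subset[0,1]^s,
$$
and this retracts by deformation onto the first cube.

Finally, each $S\in Q$ is totally ordered, so we have a functor $Q^o\to\Delta^o$. It is cofinal, being the filtered union of the cofinal functors of \cite[Lemma 1.2.4.17]{Lu}.
\end{proof}

\begin{prop}\label{real.prop}
There is a functor $\A_\bullet\mapsto\|\A_\bullet\|$ from simplicial objects in $\Cat(k)$ to $\Cat(k)$, with a natural functor $\A_0\to\|\A_\bullet\|$ and a natural equivalence
$$
T(\|\A_\bullet\|)\cong|T(\A_\bullet)|
$$
of objects under $T(\A_0)$.
\end{prop}

\begin{proof}
Pull $\A_\bullet$ back to $V^\infty$. Restrict to $V^n$, and apply $P$ successively in the first, second, \dots, $n$-th variable. Call the result $P_n$, so that $P_0=\A_0$. Lemma~\ref{p.le} gives functors $P_n\to P_{n+1}$. By induction, it also gives natural equivalences between $T(P_n)$ and the colimit of $T(\A_\bullet)$ over $V^n$, compatible with these functors. Put $\|\A_\bullet\|=\operatorname{colim}_nP_n$, and apply (T2) and Lemma~\ref{cof.le}.
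\end{proof}

\begin{corr}\label{h.corr}
There is a functor $H$ from simplicial presheaves on $\F$ to $\Cat(k)$ with the following properties.
\begin{enumerate}
\item There is a natural equivalence $T(H(X))\cong T_!(X)$.
\item For $\A\in\Cat(k)$, there is a natural chain of Hochschild equivalences between $H(h_\A)$ and $\A$.
\item A vertex of $X(k)$ determines an object of $H(X)$, and the equivalences in the first two statements respect these markings.
\end{enumerate}
\end{corr}

\begin{proof}
Form the bar construction
$$
\B_n(X)=\coprod_{F_0\to\dots\to F_n}\ \coprod_{X_n(F_n)}F_0,
$$
where the first union runs over chains of functors in $\F$. Put $H(X)=\|\B_\bullet(X)\|$. Since $T$ preserves disjoint unions, $|T(\B_\bullet(X))|$ is the Bousfield--Kan formula for $T_!(X)$. This gives the first claim.

For $X=h_\A$, composition of functors maps $\B_\bullet(X)$ to the constant simplicial object $\A$. We obtain functors
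$$
H(h_\A)\to\|\A\|\leftarrow\A.
$$
The right one lies in $W$ by Proposition~\ref{real.prop}. The left one induces the map $T_!(h_\A)\to T(\A)$, so it lies in $W$ by Proposition~\ref{dens.prop}.

Finally, a vertex of $X(k)$ singles out a summand $k\subset\B_0(X)$, hence an object of $H(X)$. The induced map $T(k)\to T_!(X)$ is the one given by this vertex. For $X=h_\A$, the summand maps to the corresponding object of $\A$.
\end{proof}

\section{Comparison.}\label{comp.sec}

\begin{theorem}\label{cat.thm}
The functor $T$ induces equivalences
$$
\Cat(k)[W^{-1}]\cong\Cyc(k),\qquad\Cat_*(k)[W^{-1}]\cong\Cyc_*(k).
$$
\end{theorem}

\begin{proof}
The $\infty$-category $\Pp(\F)$ is the localization of simplicial presheaves at the pointwise weak equivalences. By Corollary~\ref{h.corr}, $H$ sends these to $W$. It thus descends to a functor
$$
H:\Pp(\F)\to\Cat(k)[W^{-1}],\qquad T\circ H\cong T_!.
$$
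Every morphism in $\Pp(\F)$ is represented by a map of simplicial presheaves. Hence $H$ inverts every morphism inverted by $T_!$.

Put $G(M)=H(\Phi_M)$. By Proposition~\ref{dens.prop}, $T\circ G\cong\id$. By the same proposition, $T_!$ inverts the natural map $h_\A\to\Phi_{T(\A)}$. We thus have natural equivalences
$$
\A\cong H(h_\A)\cong H(\Phi_{T(\A)})=G(T(\A))
$$
of functors $\Cat(k)\to\Cat(k)[W^{-1}]$. By the universal property of localization, $G\circ T\cong\id$.

For the second equivalence, use presheaves under $h_k$. Since $h_k$ is cofibrant, these form the localization of simplicial presheaves with a marked vertex in $X(k)$. A marked object of $\A$ marks $h_\A$, and a map $T(k)\to M$ marks $\Phi_M$. All the maps above respect the markings, by Corollary~\ref{h.corr}, so the same argument applies.
\end{proof}

To pass from categories to algebras, we would like to take the sum of all Hom-groups. This is only functorial for functors that are injective on objects. We get around the problem by the following criterion. It is \cite[Lemma 1.3.6]{Hi}, and it also follows from the main theorem of \cite{MG}.

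\begin{lemma}\label{loc.le}
Let $\pi:\E\to\E'$ be an isofibration of ordinary categories. Assume that for every finite chain of composable morphisms in $\E'$, the category of its lifts to $\E$ is weakly contractible. Then $\pi$ is a localization at the class of morphisms that it inverts.\qed
\end{lemma}

\begin{theorem}\label{alg.thm}
The functor $T$ induces an equivalence
$$
\Alg(k)[W^{-1}]\cong\Cyc_*(k).
$$
\end{theorem}

\begin{proof}
By Theorem~\ref{cat.thm}, it suffices to show that the embedding $\Alg(k)\subset\Cat_*(k)$ becomes an equivalence after inverting $W$.

Let $\E$ be the category whose objects are marked categories $(\A,o)$ equipped with a set $S$ and a surjection $S\to\Ob\A$. A morphism is a marked functor together with a compatible injection $S\to S'$. Let $\E_0\subset\E$ be the part lying over $\Alg(k)$.

Both $\E\to\Cat_*(k)$ and $\E_0\to\Alg(k)$ satisfy the assumptions of Lemma~\ref{loc.le}. Indeed, a chain $\A_0\to\dots\to\A_n$ has the lift $S^0_i=\coprod_{j\leq i}\Ob\A_j$. The natural maps
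$$
S_\bullet\to S_\bullet\sqcup S^0_\bullet\leftarrow S^0_\bullet
$$
then contract the category of all lifts. So both functors become equivalences once we invert $W$ and its preimage.

Given an object of $\E$, we denote an element $s\in S$ and its image in $\Ob\A$ by the same letter. Put $\Gamma_k=\Gamma\otimes_\Z k$. Enlarge $\A$ to a category $\A'$ by adding one object $z$, with
\begin{gather*}
\A'(a,z)=\bigoplus_{(i,s)\in\N\times S}\A(a,s),\qquad
\A'(z,a)=\bigoplus_{(i,s)\in\N\times S}\A(s,a),\\
\A'(z,z)=\Gamma_k\oplus\bigoplus_{(i,s),(j,t)\in\N\times S}\A(s,t).
\end{gather*}
Composition is matrix multiplication, with $\Gamma_k$ acting on the index in $\N$. The construction is functorial on $\E$, because the maps $S\to S'$ are injective.

Lemma~\ref{exc.le} applies to $\A\subset\A'$, and the quotient is $\Gamma_k$ with a zero object added. Since $T(\Gamma_k)=0$, the inclusion $\A\subset\A'$ lies in $W$. Moreover, every object of $\A$ is a retract of $z$.

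Let $\A''$ be the category of formal sums $a\oplus z$ with $a\in\A$, and mark the object $o\oplus z$. Let $U$ be the endomorphism algebra of this object. Block-diagonal matrices give the middle functor in the natural diagram
\begin{equation}\label{zig.eq}
\A\longleftarrow\A\times\Gamma_k\longrightarrow\A''\longleftarrow U
\end{equation}
in $\Cat_*(k)$. The last functor is a Morita equivalence. Up to Morita equivalence, the first two are the projection $\A\sqcup\Gamma_k\to\A$ and the evident functor $\A\sqcup\Gamma_k\to\A'$. Hence all three lie in $W$.

We have obtained a functor $U:\E\to\Alg(k)$. By \eqref{zig.eq}, after localization it is a right inverse to the embedding. If $\A$ has one object, then all of \eqref{zig.eq} lies in $\Alg(k)$. Restricting to $\E_0$, we see that $U$ is a left inverse as well.
\end{proof}

\begin{corr}
For any connective cyclotomic $THH(k)$-module $M$ and any map $THH(k)\to M$, there is an associative unital $k$-algebra $A$ such that $THH(A)\cong M$ under $THH(k)$. It is unique up to a chain of Hochschild equivalences. Any functor from $\Alg(k)$ to an $\infty$-category that inverts Hochschild equivalences factors uniquely through $THH:\Alg(k)\to\Cyc_*(k)$.\qed
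\end{corr}

\begin{corr}
In $\Alg(k)[W^{-1}]$, we have natural equivalences
$$
\Map(k\times k,A)\cong\Omega^\infty TC(A),\qquad\Map(k[x],A)\cong\Omega^\infty TR(A),
$$
where $TC$ and $TR$ are the integral theories. Moreover, among functors from $\Cat(k)$ to spaces that invert $W$ and receive a map from $\Ob$, the functor $\Omega^\infty TC$ is initial.
\end{corr}

\begin{proof}
As objects under $T(k)$, we have
$$
T(k\times k)\cong T(k)\oplus T(k),\qquad T(k[x])\cong T(k)\oplus\bigl(T(k)\otimes\widetilde{THH}(\Ss[x])\bigr).
$$
In cyclotomic spectra, $\Ss$ corepresents $TC$ \cite{NS}. The reduced spectrum $\widetilde{THH}(\Ss[x])$ corepresents $TR$ on bounded below objects \cite{Mc}. The first claim now follows from Theorem~\ref{alg.thm}.

For the second claim, note that $k$ corepresents $\Ob$ in $\Cat(k)$. By Theorem~\ref{cat.thm}, it corepresents $\Omega^\infty TC$ in $\Cat(k)[W^{-1}]$. It remains to apply the Yoneda lemma.
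\end{proof}

\begin{exa}
For $k=\mathbb{Q}$, we have $T(k)=\mathbb{Q}$, and all the spectra $M^{tC_p}$ vanish. Algebras up to Hochschild equivalence are then the same as connective mixed complexes with a marked class in $HC^-_0$. In this case, the Connes--Tsygan differential and the class of the unit are the only structure.
\end{exa}

\begin{exa}
Let $k=\mathbb{F}_p$, and take $\alpha\in\Z_p^\times$. Multiply the Frobenius map of $T(k)$ by $\alpha$, and mark the resulting cyclotomic module by the zero map. By Theorem~\ref{alg.thm}, it comes from an algebra $A$. The Hochschild homology of $A$ is one-dimensional and lies in degree $0$. The Frobenius map from $TC^-_0(A)\cong\Z_p$ to $TP_0(A)$ is $\alpha$ times the canonical isomorphism. So finiteness of Hochschild homology does not even force Frobenius eigenvalues to be algebraic numbers.
\end{exa}

\end{document}
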